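\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\p}{{\mathbb P}}
\newcommand{\g}{{\mathbb G}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\oo}{{\mathcal O}}
\newcommand{\II}{\operatorname{II}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\Herm}{\operatorname{Herm}}

\begin{document}
\title{Manifolds close to the bound in Zak's theorem on linear normality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the complex projective manifolds of dimension $n\geq 7$
whose secant variety has dimension at most $3n/2+2$ and is not the
whole ambient space. The proof rests on a refinement of Zak's
inequality involving the Gauss map of the secant variety.
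\end{abstract}
\maketitle

\section{Introduction}
Let $X\subset\p^N$ be a non-degenerate complex projective manifold of
dimension $n$ whose secant variety $SX$ is not $\p^N$. Zak proved that
$\dim SX\geq 3n/2+1$, and that only the four Severi varieties give
equality \cite[Ch.~II and IV]{zak}. The two largest ones are the
Grassmannian $\g(1,5)\subset\p^{14}$ and the $16$-dimensional
$E_6$-variety $\E\subset\p^{26}$. In this note we determine the
manifolds that exceed this bound by at most one:

\begin{theorem}\label{thm:main}
Let $X\subset\p^N$ be a non-degenerate manifold of dimension $n\geq 7$
with $SX\neq\p^N$. Then $\dim SX\leq 3n/2+2$ if and only if $X$ is one
of the following:
\begin{enumerate}
\item[(i)] a smooth linear section of $\g(1,5)$ of codimension at most
$1$, or of $\E$ of codimension at most $2$;
\item[(ii)] a smooth section of the cone over $\g(1,5)$ in $\p^{15}$,
or of the cone over $\E$ in $\p^{27}$, by a hypersurface of degree
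$m\geq 2$ missing the vertex;
\item[(iii)] $\g(1,6)\subset\p^{20}$, or an isomorphic projection of it
to $\p^{19}$ or $\p^{18}$.
\end{enumerate}
\end{theorem}

Zak's bound amounts to saying that a manifold is linearly normal when
$2N\leq 3n+1$. The exceptions in the next three cases can now be listed:

\begin{corollary}\label{cor:main}
A non-degenerate manifold $X\subset\p^N$ of dimension $n\geq 7$ with
$2N\leq 3n+4$ is linearly normal, unless it is an isomorphic projection
of a manifold in Theorem \ref{thm:main}. In particular, it is linearly
normal if $n\notin\{7,8,10,14,15,16\}$.
\end{corollary}

Let $\delta:=2n+1-\dim SX$ be the secant defect and let
$\epsilon:=n-2\delta$, so that Theorem \ref{thm:main} covers
$\epsilon\leq 2$. The case $\epsilon=0$ is Zak's. The case $\epsilon=1$
was studied by Fujita \cite{fuj}, Ohno \cite{ohn} and Russo \cite{rus}.
Russo \cite{rus} and Fu \cite{fu} went further for \emph{LQEL
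manifolds}, those in which two general points lie on a
$\delta$-dimensional quadric. As far as we know, the case $\epsilon=2$
was open without that assumption. The assumption is a real restriction
here, since the manifolds in (ii) are of general type for large $m$.

Our method needs $\delta\geq 3$, so it leaves open the sixfolds with
$\delta=2$ (for fourfolds, see \cite{ccr}). Nor does it answer the
general question of Lazarsfeld and Van de Ven \cite{lv}, whether
$SX\neq\p^N$ forces $\delta\leq 8$.

After an isomorphic projection we may assume that $SX$ is a
hypersurface. Then the tangent spaces at general points $x,y\in X$ span
a hyperplane $H_{xy}$. If $\delta\geq 3$ then $X$ embeds in
$\p^{2n-2}$, so $H^1(\oo_X)=0$ and $\oo_X(1)$ generates the Picard
group by the Barth--Larsen theorem \cite[\S 3.2]{laz}. Hence the map
$(x,y)\mapsto H_{xy}$ is given by sections of $\oo_{X\times X}(a,a)$
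without fixed divisor, for some $a\geq 1$. This integer sharpens Zak's
inequality $n\geq 2\delta$:

\begin{theorem}\label{thm:bound}
Let $X\subset\p^N$ be a non-degenerate manifold of dimension $n$ such
that $\delta\geq 3$ and $SX$ is a hypersurface.
\begin{enumerate}
\item[(i)] $n\geq 2\delta+2a-2$. The inequality is strict if the image
of $X$ under projection from a general tangent space is a cone.
\item[(ii)] If $a=1$ then $SX$ is a cubic, singular along $X$.
\end{enumerate}
\end{theorem}

\section{Proofs}\label{sec:proofs}
We argue with second fundamental forms, following Griffiths--Harris
\cite{gh} and Landsberg \cite{lan}, who found Clifford modules in this
setting. The global input is the following form of the theorem on
tangencies.

\begin{theorem}\label{thm:tangency}
Let $X\subset\p^N$ be a non-degenerate manifold of dimension $n$. If a
hyperplane is tangent to $X$ along an irreducible subvariety $\Gamma$,
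then $\bigcup_{x\in\Gamma}T_xX$ has dimension $n+\dim\Gamma$.
\end{theorem}

\begin{proof}
This follows from \cite[Ch.~I, Theorem 1.4]{zak}, as in the proof of
\cite[Theorem 1]{sie}.
\end{proof}

Hats denote affine cones. Let $F\subset\p(V)$ be an irreducible
hypersurface, $H$ a general point of its dual $F^*$, and
$\hat\Pi:=(\hat T_HF^*)^\perp$. Thus $\Pi$ is the closure of the fibre
of the Gauss map over $H$. Each $u\in\hat\Pi$ is conormal to $F^*$ at
$H$. So it defines a second fundamental form $G_u$ on
$\hat T_HF^*/H=(\ker H/\hat\Pi)^*$, which is linear in $u$. We need two
classical facts.

\begin{lemma}\label{lem:dual}
{\rm (i)} For general $u\in\hat\Pi$ the form $G_u$ is non-degenerate,
and $G_u^{-1}$ is the second fundamental form of $\hat F$ at $u$
relative to $H$.

{\rm (ii)} Assume that no non-zero cubic has all its partial derivatives
among the $G_u$. If $G_u=0$, then $u$ vanishes on $F^*$, that is, $u$
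lies in the vertex of $F$. The assumption holds if the $G_u$ are
multiples of one form of rank at least $2$.
\end{lemma}

\begin{proof}
Differentiating $\langle u,dH\rangle=\langle du,H\rangle=0$ on the
conormal variety shows that both second fundamental forms pull back to
$-\langle du,dH\rangle$. This gives (i). The derivatives of the third
fundamental form belong to the second one \cite[\S 1]{gh}. In (ii) it
therefore vanishes, and $F^*$ lies in its second osculating space.
\end{proof}

From now on $X\subset\p(V)$ is as in Theorem \ref{thm:bound}. Fix a
general $x\in X$. Put $T:=\hat T_xX/\hat x$ and $R:=V/\hat T_xX$, so
that $\dim R=n+2-\delta$, and let $\II:S^2T\to R$ be the second
fundamental form. Let $W\subset\p(R)$ be the image of $X$ under
projection from $T_xX$. By Terracini's lemma, $W$ is a non-degenerate
hypersurface whose tangent hyperplanes are the $H_{xy}$.

The tangent variety of $X$ equals $SX$ \cite{fh}. So for general
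$v\in T$ the image of $\II(v,\cdot)$ is the kernel of some
$P_v\in R^*$, and $K_v:=\ker\II(v,\cdot)$ has dimension $\delta-1$.
Comparing dimensions, $\hat W$ is the closure of the image of
$v\mapsto\II(v,v)$. In particular $\II$ is surjective. These last two
assertions hold, for the same reason, whatever the codimension of $SX$.

Let $r$ be the rank of the quadric $p:=P_v\circ\II$, let $S_v$ be its
kernel, and put $t:=n-\delta-r$. Let $\p(R_0)$ be the Gauss fibre of $W$
over $P_v$. Up to a scalar, $p$ is the pull-back of the second
fundamental form of $\hat W$ by $\II(v,\cdot)$. Hence
$$\dim W^*=r,\qquad \dim R_0=t+1,\qquad
S_v=\II(v,\cdot)^{-1}(R_0)\supset K_v\oplus\C v.$$
For $w\in S_v$ near $v$, the tangent hyperplane at $\II(w,w)$ is again
$P_v$, so $\II(S_v,S_v)\subset R_0$. Thus each $w\in S_v$ induces a map
$A_w:T/S_v\to\ker P_v/R_0$, and $A_v$ is an isomorphism. Denote by
$g_u$, $u\in R_0$, the second fundamental forms of $W^*$ at $P_v$. By
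Lemma \ref{lem:dual}(i), $g_{\II(w,w)}=2A_wp^{-1}A_w^T$, and so
\begin{equation}\label{eq:g}
g_{\II(w,w')}=A_wp^{-1}A_{w'}^T+A_{w'}p^{-1}A_w^T
\qquad(w,w'\in S_v).
\end{equation}

Choose a general $y\in X$ with $H:=H_{xy}=P_v$. We reserve the symbols
$\Pi$ and $G$ for the hypersurface $SX$ at this hyperplane, and we put
$Y:=(SX)^*$.

\begin{lemma}\label{lem:contact}
We have $\dim Y=2r$ and $\dim\Pi=\delta+2t+1$. The hyperplane $H$ is
tangent to $X$ along an irreducible variety $\Gamma\subset\Pi$ of
dimension $\delta+t$, containing $x$ and $y$, such that:
\begin{enumerate}
\item[(i)] $S\Gamma=\Pi$, and $G_x$ has rank $r$ and kernel $T_HW^*$;
\item[(ii)] if a quadric $q$ of $\Pi$ contains $\Gamma$, then the
projection of $\Gamma$ from the vertex of $q$ has dimension at least
$\delta$, the rank of $q$ is at least $\delta+2$, and $\Gamma$ is not a
cone;
\item[(iii)] $S_v\cap(K_{v'}\oplus\C v')=0$ for general $v'\in T$. In
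particular, $0\leq t\leq\epsilon$.
\end{enumerate}
\end{lemma}

The inequality $t\leq\epsilon$ is a case of Sierra's bound
\cite[Theorem 1]{sie}.

\begin{proof}
The sum map pulls the second fundamental form of $\widehat{SX}$ back to
the direct sum of those of $\hat X$ at $x$ and $y$. So $\dim Y=2r$,
which gives $\dim\Pi$. The pairs $(x,H_{xy})$ sweep out an irreducible
variety of dimension $n+r$. Its fibre over $H$ has dimension $n-r$ and
is smooth at $x$ and $y$. Let $\Gamma$ be the component through $x$.
Then $\Gamma\subset\Pi$ by Terracini's lemma. The tangent space of
$\Gamma$ at $x$ is contained in $S_v$, hence equal to it.

Let $B$ be the blow-up of $X\times X$ along the diagonal, with
exceptional divisor $\Delta$, hyperplane classes $h_1,h_2$ and
involution $\iota$. The secant lines form a rank $2$ subbundle
$\mathcal U\subset V\otimes\oo_B$ with
$\det\mathcal U^*=h_1+h_2-\Delta$. For general $z\in\langle x,y\rangle$,
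the lines through $z$ form a smooth subvariety of $B$ of dimension
$\delta$, by generic smoothness. Let $\Sigma$ be its component through
$(x,y)$. As $z\notin X$, the projections $\Sigma\to X$ are finite, and
$\mathcal U|_\Sigma=\oo\oplus\oo(-h_i)$ for $i=1,2$. Therefore
\begin{equation}\label{eq:sigma}
h_1=h_2=\Delta\quad\text{on }\Sigma,\quad\text{and this class is ample.}
\end{equation}
So $\Sigma$ contains fixed points of $\iota$, whence
$\iota(\Sigma)=\Sigma$. The image $\Sigma'\subset X$ of $\Sigma$ lies in
$\Gamma$ and contains $y$. The nearby pairs with the same hyperplane $H$
thus lie in $\Gamma\times\Gamma$, and $S\Gamma=\Pi$. The point $x$ is
conormal to $Y$ along $W^*$, so $T_HW^*\subset\ker G_x$. Hence $G_x$,
and likewise $G_y$, has rank at most $r$. Their sum is non-degenerate,
which proves (i).

For (ii) we may choose $x,y\in\Gamma$ and $z$ general, so that
$q(z)\neq 0$. We claim that $\Sigma'$ misses the vertex of $q$. Let
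$x_0$ be the first image of a point of $\Sigma$, and suppose that it
lies in the vertex. If the point is off $\Delta$, its secant line lies
in $q$, contradicting $q(z)\neq 0$. If it is on $\Delta$, then $\Sigma$
is transversal to $\Delta$ there, being smooth and $\iota$-invariant. An
invariant arc transversal to $\Delta$ gives an arc
$x_0+\tau z+O(\tau^2)$ in $\hat\Gamma$. On it
$q=\tau^2q(z)+O(\tau^3)$, which is again impossible. This proves the
claim. So projection from the vertex is finite on $\Sigma'$, and the
first two assertions follow. If $\Gamma$ were a cone with vertex $u$,
the pairs $(x+\tau u,y-\tau u)$, where $z=x+y$, would give
$u\in\Sigma'$. But $u$ would lie in the vertex of $q$, because $\Gamma$
spans $\Pi$.

Finally, Theorem \ref{thm:tangency} says that $\II(v',\cdot)$ is
injective on $S_v$ for general $v'$. Moreover $P_v$ vanishes on
$\II(v',S_v)$ but not on $\II(v',v')$. This gives (iii).
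\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bound}]
The map $B\dashrightarrow Y$ is regular near $\Sigma$ and constant on
it. By \eqref{eq:sigma}, the line bundle defining it is
$a(h_1+h_2-2\Delta)$. Let $\mathcal L$ be its restriction to the blow-up
$\tilde X$ of $X$ at $x$. Let $\ell$ be a general line in the
exceptional divisor $E=\p(T)$. Then $\mathcal L\cdot\ell=2a$.

Let $\mathcal T$ be the bundle of affine tangent spaces, pulled back to
$\tilde X$. The natural map $\mathcal T\to R\otimes\oo$ vanishes on $E$,
so it induces $\sigma:\mathcal T(E)\to R\otimes\oo$. At $[v]\in E$ this
is $\II(v,\cdot)$. Thus $\sigma$ has cokernel of rank one at the general
points of both $\tilde X$ and $E$. The double dual of this cokernel is
$\mathcal L$, so
$$c_1(\mathcal L)+D=c_1(\ker\sigma)-c_1(\mathcal T(E))$$
for an effective divisor $D$ not containing $E$. The sheaf $\ker\sigma$
is reflexive, hence locally free along $\ell$. Its restriction to $\ell$
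is a subsheaf of full rank of $\ker(\sigma|_\ell)$. Therefore
\begin{equation}\label{eq:degree}
2a\leq n+1+\deg\ker(\sigma|_\ell).
\end{equation}
Now $\ker(\sigma|_\ell)=\oo(-1)\oplus\mathcal K(-1)$, where
$\mathcal K\subset T\otimes\oo_\ell$ has general fibre $K_v$. By Lemma
\ref{lem:contact}(iii), $\mathcal K$ has no trivial summand. So
$\deg\mathcal K\leq-(\delta-1)$, and $2a\leq n-2\delta+2$.

If $W$ is a cone with vertex $u$, repeat the argument with $R/\C u$ in
place of $R$. The bundle $\mathcal L$ is unchanged. Each $K_v$ is
replaced by a $\delta$-dimensional space containing it and contained in
$S_v$. By Lemma \ref{lem:contact}(iii) there is now at most one trivial
summand, and \eqref{eq:degree} gives $2a\leq n-2\delta+1$. This proves
(i).

Assume $a=1$, and embed $X$ in $\p(V')$ with $V':=H^0(\oo_X(1))^*$. Then
$H_{xy}=h(x,y,\cdot)$ for a trilinear form $h$ on $V'$ whose last
argument factors through $V$. For fixed $x$ and a curve $y(\tau)$ in
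$\hat X$ we have $h(x,y,y)=h(x,y,y')=0$, and hence $h(x,y',y)=0$. So the
skew part $\omega$ of $h(x,\cdot,\cdot)$ satisfies $\omega(y,y')=0$.
Differentiating, $\omega(y,y'')=0$. The second fundamental form of
$X\subset\p(V')$ is surjective at a general point, so $\omega=0$.

As $H_{xy}=H_{yx}$, the form $h$ is also symmetric up to sign in its
first two arguments. It is therefore symmetric, and defined on $V$. Its
cubic is singular along $X$, since $h(x,y,\cdot)$ vanishes on the
diagonal, and so it contains $SX$. Finally $SX$ is singular along $X$,
because $W$ is not linear, so $\deg SX\geq 3$. This proves (ii).
\end{proof}

\begin{remark}\label{rem:equality}
If $n=2\delta+2a-2$ then $\mathcal K=\oo(-1)^{\delta-1}$. Let $\ell$ be
spanned by $v$ and $e$. Each non-zero $w\in K_v$ then extends to a
section $w+\tau w'\in K_{v+\tau e}$ with $0\neq w'\in K_e$. In
particular, $\II(w,e)=-\II(v,w')$.
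\end{remark}

The remaining ingredients of Theorem \ref{thm:main} are Lemma
\ref{lem:hurwitz} and Theorem \ref{thm:cubic}, proved in Section
\ref{sec:cubic}, and some known results on the variety
$L_x\subset\p(T)$ of lines of $X$ through $x$. Recall that $\II$
vanishes on $L_x$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The secant varieties of $\g(1,5)$ and $\E$ are cubic hypersurfaces, and
$\dim S\g(1,6)=17$. So the listed manifolds satisfy the inequality.

Conversely, assume $\epsilon\leq 2$. Then $\delta\geq 3$. The manifolds
in (i) and (ii) are linearly normal, as is $\g(1,6)\subset\p^{20}$, so
we may project and assume that $SX$ is a hypersurface. If $a=1$, Theorems
\ref{thm:bound}(ii) and \ref{thm:cubic} give (i) or (ii). Otherwise
Theorem \ref{thm:bound}(i) shows that $a=\epsilon=2$ and that $W$ is not
a cone. Then $r=\delta+2-t$ with $0\leq t\leq 2$.

By Lemma \ref{lem:contact}(i), the form $\det G$ of degree $2r$ has
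multiplicity at least $r$ along $\Gamma$. The entries of the adjugate of
$G$ have degree $2r-1$ and multiplicity at least $r-1$. Since
$S\Gamma=\Pi$, no form has multiplicity along $\Gamma$ greater than half
its degree. So each irreducible factor of $\det G$ has multiplicity
exactly half its degree.

\medskip\noindent\emph{Case $t=0$.}
Here $\Gamma$ is a hypersurface in $\Pi$, hence a quadric $\{q=0\}$, and
$qG^{-1}$ has linear entries. Lemmas \ref{lem:contact}(ii) and
\ref{lem:hurwitz} give $r=8$. So $X$ is an LQEL manifold with $n=14$ and
$\delta=6$. By \cite[\S 2]{rus}, $L_x\subset\p^{13}$ is a non-degenerate
prime Fano manifold of dimension $8$ and index $6$, whose general entry
locus is a single quadric.

By Mukai's classification \cite{muk}, $L_x$ is a linear section of the
spinor tenfold or a projection of $\g(1,5)$. The latter has reducible
entry loci, so it does not occur. The quadrics containing the former
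make up a $10$-dimensional space and satisfy a quadratic relation. As
$\dim R=10$, the hypersurface $W$ is a quadric. Then $a=1$, a
contradiction.

\medskip\noindent\emph{Case $t=1$.}
Here $\Gamma$ has codimension $2$ in $\Pi$. It lies on no quadric of
rank at most $4$, so it is not of minimal degree, and
$\deg\Gamma\geq 4$. Consider an irreducible factor of $\det G$ of degree
$2\mu$. Its general plane section is an irreducible curve with four
$\mu$-fold points, no three collinear. By B\'ezout's theorem, this curve
lies in the conic through these four points and a fifth point of the
curve. So all the factors of $\det G$ are quadrics containing $\Gamma$,
of rank at least $\delta+2\geq 5$.

Let $q$ be one of them. By Klein's theorem, the ideal of $\Gamma$ is
$(q,F)$ with $\deg F\geq 2$. The adjugate of $G$ has entries of degree
$2r-1$ in $(q,F)^{r-1}$. Divide it by the largest possible power of $q$
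and reduce modulo $q$. The result is a power of $F$ times a non-zero
symmetric matrix $M$ of forms of degree at most $1$. Since $G^{-1}$ has
a pole along $q$, we get $GM\equiv 0$ modulo $q$. So $M$ has linear
entries and $GM=qC$ for a constant matrix $C\neq 0$.

We claim that $C$ is invertible. The form $M=qG^{-1}C$ descends to a
generically non-degenerate form $\bar M$ on $\C^{2r}/\ker C$. Moreover
$G$ maps $\im C^T$ into $\im C$, and $q\bar M^{-1}=C^{-1}G|_{\im C^T}$
is linear. By Lemma \ref{lem:hurwitz}, $C$ has rank at least
$2\delta=2r-2$. If $C$ were singular, $G$ would be block triangular with
a diagonal block of size $1$ or $2$. Then $\det G$ would have a linear
factor or a quadratic factor of rank at most $4$. This proves the claim.

We may thus take $M=qG^{-1}$. Polarization gives
$G_uM_x+G_xM_u=2q(x,u)I$. As $x$ is not in the vertex of $q$, it follows
that $\ker G_x=\im M_x$, and that $G_u$ vanishes on
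$\ker G_x=T_HW^*$ whenever $q(x,u)=0$. Now $\hat\Pi$ maps onto $R_0$,
since $\Pi$ contains every general $y'$ with $H_{xy'}=H$. So the $g_u$
are the restrictions of the $G_u$, and they are multiples of one form of
rank $r$. As $\dim R_0=2$, Lemma \ref{lem:dual}(ii) shows that $W$ is a
cone, a contradiction.

\medskip\noindent\emph{Case $t=2$.}
Here $W^*\subset\p^{\delta+3}$ has dimension $\delta\geq 3$. It is
non-degenerate and not a cone, because $W$ has these two properties. A
non-degenerate variety of codimension at least $3$, whose secant variety
exceeds it in dimension by at most $2$, is a curve, the Veronese
surface, or a cone over one of them (see \cite[\S 3.4]{rus2}). Hence
$SW^*=\p(R^*)$.

Let $v'$ be general, with Gauss fibre $\p(R_0')$. Lemma
\ref{lem:contact}(iii) gives $S_v+S_{v'}=T$. So the quadric
$(P_v+P_{v'})\circ\II$ has rank $2\delta$ and $2$-dimensional kernel
$U:=S_v\cap S_{v'}$. It is a general quadric of the system $\II$, so $X$
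has dual defect $2$ \cite[\S 3]{gh}.

We next show that $\delta\leq 4$. Suppose that $P_1+P_2=P_v+P_{v'}$ with
$P_1,P_2\in\hat W^*$. Both quadrics $P_i\circ\II$ have rank at most
$\delta$, so their kernels contain $U$. The tangent vectors at $P_v$ to
the set of such $P_1$ fill $(R_0+R_0')^\perp$, by generic smoothness of
the sum map. Therefore $\II(U,T)\subset(R_0+R_0')\cap\ker P_v$. Since
$R_0'\not\subset\ker P_v$, the map $A_w$ has rank at most $2$ for every
$w\in U$.

Take $v'=v+\tau e$ with $e$ general. Let $U_0$ be the limit of $U$, and
$\dot P$ the derivative of $P_{v'}$, at $\tau=0$. Then
$\dot P\circ A_v=-p(e,\cdot)$. For $w\in U_0$ the map $A_w$ has rank at
most $2$, and $\dot P\circ A_w=0$. On the other hand, let
$0\neq w\in K_v$. Then $A_v^{-1}A_w$ is skew with respect to $p$ by
\eqref{eq:g}. It does not kill $e$, by Remark \ref{rem:equality} and
Lemma \ref{lem:contact}(iii). So $\dot P\circ A_w\neq 0$.

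Hence $U_0\cap K_v=0$, and $\Lambda:=\II(v,U_0)$ is a plane in
$R_0\cong\C^3$. By \eqref{eq:g}, for $u\in\Lambda$ the form $g_u$ has
rank at most $4$ and $g_u(\dot P,\dot P)=0$. If $\delta\geq 5$, then
$\Lambda$ is one of the finitely many planes in $\{\det g=0\}$. One of
them occurs for a Zariski dense set of vectors $e$, and then $g_u=0$ on
it. By Lemma \ref{lem:dual}(ii), $W$ would be a cone. So $\delta\leq 4$.

By \cite[Theorem 2.4]{ein}, $X$ is a Fano manifold of index
$(n+4)/2=\delta+3$ covered by lines. So $L_x\subset\p^{2\delta+1}$ is
smooth of pure dimension $\delta+1$, hence irreducible. It is
non-degenerate because the index exceeds $(n+1)/2$ \cite[\S 2]{hw}. As
$\delta\leq 4$, Zak's bound gives $SL_x=\p(T)$. The secants of $L_x$
through $[v]$ therefore sweep out a $3$-dimensional cone. This cone lies
in the fibre of $\p(T)\dashrightarrow W$, which is smooth of dimension
$\delta-1$ at $[v]$. Thus $\delta=4$ and the cone is a $\p^3$.

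The entry locus of $[v]$ is a surface in this $\p^3$ on which $\II$
vanishes. As in the proof of Lemma \ref{lem:contact}, each of its
components contains both ends of a secant through $[v]$. So it is an
irreducible quadric, and $L_x\subset\p^9$ is a $5$-dimensional LQEL
manifold of secant defect $2$. An LQEL manifold of dimension $k$ and
defect $2$ is a prime Fano manifold of index $(k+2)/2$, or an isomorphic
projection of a Segre product of two projective spaces (see
\cite[\S 2]{rus} and \cite[Theorem 2.2]{ir}). The first option fails by
parity. The projection of $\p^2\times\p^3$ to $\p^9$ has reducible entry
loci. Hence $L_x=\p^1\times\p^4$.

A Fano manifold of Picard number one with the same variety of minimal
rational tangents as an irreducible Hermitian symmetric space is
isomorphic to it \cite{mok}. So $X\cong\g(1,6)$, and we are in case
(iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
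If $X$ is not linearly normal, its embedding $X'\subset\p^M$ by
$|\o_X(1)|$ satisfies $\dim SX'\leq N<M$. Apply Theorem \ref{thm:main}
to $X'$.
\end{proof}

\section{A result on cubic secant varieties}\label{sec:cubic}
It remains to prove the two results used above. Let $\K$ be the
complexified quaternions or octonions, of dimension $\rho=4$ or $8$.
Write the elements of the space $J$ of Hermitian $3\times 3$ matrices
over $\K$ as $(\pi,e,\lambda)\in\Herm_2(\K)\oplus\K^2\oplus\C$, with
$\pi=(\xi,\eta,w)\in\C^2\oplus\K$. If $L_w$ denotes left multiplication
by $w$, then
\begin{equation}\label{eq:det}
\det(\pi,e,\lambda)=\lambda(\xi\eta-|w|^2)-
e^T\begin{pmatrix}\eta I&-L_w\\-L_w^T&\xi I\end{pmatrix}e.
\end{equation}

We use the following standard facts (see \cite[Ch.~III and IV]{zak}).
\begin{itemize}
\item The derivatives of $\det$ generate the ideal of the Severi variety
$Z\subset\p(J)$, which is $\g(1,5)$ or $\E$. It is arithmetically
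Cohen--Macaulay of dimension $2\rho$, and contains no linear space of
codimension at most $2$.
\item Along $\hat Z\setminus 0$, the Hessian of $\det$ is non-degenerate
in the normal directions.
\item The quadrics in $e$ that appear in \eqref{eq:det} define
$\p^1\times\p^3\subset\p^7$ or the spinor tenfold in $\p^{15}$. The
secant lines of either variety fill the ambient space.
\item The projection $\hat Z\to\{\xi\eta=|w|^2\}$ is smooth over the
non-zero points $\pi$. The fibre there is a graph over the kernel of the
matrix in \eqref{eq:det}. The fibre over $0$ has dimension $3\rho/2$.
\end{itemize}

\begin{lemma}\label{lem:hurwitz}
Let $q$ be a quadratic form of rank $l+2\geq 5$ on a vector space
$\hat\Pi$. Let $M$ be a symmetric matrix of linear forms on $\hat\Pi$
such that $\det M\neq 0$ and $qM^{-1}$ has linear entries. Then $M$ has
size $2\rho$ with $\rho\geq l$. If $\rho\leq l+2$, then $\rho=4$ or $8$.
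In that case, in a suitable basis, $q$ and $M$ are the pull-backs of
$\xi\eta-|w|^2$ and of the matrix in \eqref{eq:det} by a linear map
$\hat\Pi\to\Herm_2(\K)$.
\end{lemma}

\begin{proof}
Write $q=\xi\eta-q'(w)$, and let $x,y$ be the corresponding hyperbolic
pair. Polarizing $M\cdot qM^{-1}=qI$ shows that $\ker M_x$ and
$\ker M_y$ are complementary, and that both are isotropic for every
$M_w$. So $M$ has the shape in \eqref{eq:det}, with certain matrices
$D_w$ in place of $L_w$. Linearity of $qM^{-1}$ gives
$D_wD_w^T=q'(w)I$ and $D_w^TD_w=q'(w)I$. Thus $D_w$ is square, say of
size $\rho$.

By the Hurwitz--Radon theorem \cite{sha}, $l\leq 8i+2^j$ when $\rho$ is
an odd multiple of $2^{4i+j}$ with $0\leq j\leq 3$. Hence $\rho\geq l$.
If $\rho\leq l+2$, then either $\rho=4$, or $\rho=8$ and $l\geq 6$.

In these cases take orthonormal vectors $w_0,\dots,w_{l-1}$ and
normalize so that $D_{w_0}=I$. The $D_i:=D_{w_i}$, $i\geq 1$, are skew,
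anticommute, and have square $-I$. They define an orthogonal
representation of a finite group, which is determined up to isometry by
its character.

A non-empty product of distinct $D_i$ anticommutes with some $D_j$, and
so has trace zero, unless it is the full product and $l$ is even. For
$l=6$ the full product is skew, so it also has trace zero. For $l=4,8$
it is a symmetric central involution. Its non-zero eigenspaces have
dimension at least $l=\rho$, so it is $\pm I$. We may therefore assume
that $D_i=L_{u_i}$, where $u_1,\dots,u_{\rho-1}$ is an orthonormal basis
of imaginary elements of $\K$.

If $w$ is in the radical of $q'$, then $D_w$ is skew and anticommutes
with $D_1,\dots,D_{l-1}$. A basis of the skew matrices consists of the
$L_{u_i}$ together with the right multiplications by the $u_i$ (if
$\rho=4$) or the products $L_{u_i}L_{u_j}$, $i<j$ (if $\rho=8$). Each of
these commutes or anticommutes with each $D_i$. Only the $L_{u_j}$ with
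$j\geq l$ anticommute with all of them. So $D_w$ is a left
multiplication as well.
\end{proof}

The idea of the next proof is to degenerate the equation of $SX$ to the
determinant \eqref{eq:det}, and then to absorb the remaining terms one
weight at a time.

\begin{theorem}\label{thm:cubic}
Let $X\subset\p(V)$ be a non-degenerate manifold with $\delta\geq 3$ and
$\epsilon\leq 2$. If $SX$ is a cubic hypersurface singular along $X$,
then $X$ is as in Theorem \ref{thm:main}\,{\rm (i)} or {\rm (ii)}.
\end{theorem}

\begin{proof}
Keep the notation of Section \ref{sec:proofs}. Choose coordinates
$(\pi,e,\lambda)$ on $V$ such that $H=\{\lambda=0\}$ and
$\hat\Pi=\{e=\lambda=0\}$, and give them weights $0,1,2$. The
differential of the equation $f$ of $SX$ is proportional to $d\lambda$
along $\Pi$. So
$$f=\lambda q(\pi)-e^TM_\pi e+(\text{terms of weight at least }3),$$
where the quadric $q$ contains $\Gamma$. By Lemma \ref{lem:dual}(i),
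$qM^{-1}=2G$ is linear. By Lemma \ref{lem:contact}(ii), $q$ has rank
$l+2$ with $l\geq\delta$. Moreover $r=\delta+\epsilon-t\leq l+2$. Lemma
\ref{lem:hurwitz} now gives $r=\rho\in\{4,8\}$ and a weight-preserving
linear map $\varphi:V\to J$ such that $\det\circ\varphi$ is the part of
$f$ of weight $2$. This map is bijective in weights $1$ and $2$.

The $G_u$ are linear combinations of the quadrics in \eqref{eq:det}, up
to a change of basis, and $G_u=0$ for $u\in\ker\varphi$. A cubic whose
derivatives are among the $G_u$ is singular along $\p^1\times\p^3$ or
the spinor tenfold. It then contains all their secant lines, so it is
zero. By Lemma \ref{lem:dual}(ii), $f$ descends to
$\bar V:=V/\ker\varphi$.

Let $Q$ be the quadric defined by $q$ in $\p(\varphi(\hat\Pi))$, and put
$l':=\dim Q$. Then
\begin{equation}\label{eq:kernel}
\delta\leq l'\leq r,\qquad \dim\ker\varphi=\delta+2t-l'.
\end{equation}
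We claim that $\Gamma$ dominates $Q$. If $l'=\delta$, this follows from
Lemma \ref{lem:contact}(ii). Otherwise \eqref{eq:kernel} forces $t=1$,
$l'=\delta+1$ and $\dim\ker\varphi=1$, and the claim holds because
$\Gamma$ is not a cone.

Put $Z_0:=\hat Z\cap\varphi(V)$. Its components have dimension at least
$r+l'+1>3r/2$, so none of them lies over $\pi=0$. Hence $Z_0$ is
irreducible of dimension $r+l'+1$, and the intersection is transversal
over the smooth points of $\hat Q$. Since $\hat Z$ is Cohen--Macaulay,
$Z_0$ is reduced. Its ideal in $\varphi(V)$ is thus generated by the
derivatives of $\det$.

Suppose that on $\bar V$ we have
$$f=\det\circ\psi+f_k+(\text{terms of weight greater than }k),$$
where $f_k$ has weight $k\geq 3$, and each coordinate of the linear map
$\psi:\bar V\to J$ differs from that of $\varphi$ by terms of higher
weight. This holds for $k=3$ and $\psi=\varphi$. We claim that $f_k$
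vanishes on $Z_0$.

Let $m_\tau(\pi,e,\lambda):=(\pi,\tau e,\tau^2\lambda)$, and put
$\psi_\tau:=m_\tau^{-1}\psi m_\tau$, which tends to $\varphi$ as
$\tau\to 0$. Take an arc $x(\tau)$ in $\hat X$ starting at a general
$\pi\in\hat\Gamma$ in a general direction. Since $H$ is tangent at
$\pi$, the image $z(\tau)$ of $m_\tau^{-1}x(\tau)$ in $\bar V$ is
regular at $\tau=0$. It is a critical point, with critical value zero,
of
\begin{equation}\label{eq:scaled}
\tau^{-2}f\circ m_\tau=\det\circ\psi_\tau+\tau^{k-2}f_k+O(\tau^{k-1}).
\end{equation}
So $z(0)=(\pi,e,\lambda)$ is critical for $\det\circ\varphi$. This
forces $M_\pi e=0$ and determines $\lambda$, whence $z(0)\in Z_0$.

The image of $\hat T_\pi X$ in $\ker H/\hat\Pi$ has dimension $r$,
because two such images span this $2r$-dimensional space. Since $\Gamma$
dominates $Q$, it follows that $z(0)$ is a general point of $Z_0$. By
transversality, $\det\circ\psi_\tau$ is, near $z(0)$, a sum of squares
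of functions with independent differentials, holomorphic in $\tau$. By
\eqref{eq:scaled}, its gradient at $z(\tau)$ is $O(\tau^{k-2})$. Its
value there is therefore $O(\tau^{2k-4})$. As $2k-4\geq k-1$, we get
$f_k(z(0))=0$, as claimed.

Consequently $f_k(z)=d(\det)_{\varphi(z)}(\theta(z))$ for a linear map
$\theta:\bar V\to J$, whose coordinates we may take to have weight
$k-2$ more than those of $\varphi$. Replacing $\psi$ by $\psi+\theta$
increases $k$. The weights of cubics are at most $6$, so we finally
obtain $f=\det\circ\psi$.

The map $\psi$ degenerates to $\varphi$ under scaling, and agrees with
it on $\hat\Pi$. So $\psi$ is injective on $\bar V$, the section
$Z':=Z\cap\p(\psi(\bar V))$ is integral of dimension $r+l'$, and $\psi$
is transversal to $\hat Z$ at a general point of $\hat\Gamma$. Near such
a point the singular locus of $f$ is $\psi^{-1}(\hat Z)$. Viewing $\psi$
as a map on $V$, we conclude that $\psi(\hat X)\subset\hat Z'$.

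Suppose that some $x\in X$ lies in $\p(\ker\varphi)$. Taking arcs
through $x$, we find $\psi(\hat T_xX)\subset\hat Z$. By
\eqref{eq:kernel}, this vector space has dimension at least
$n+1-2t\geq 2r-1$. That is impossible, as $Z$ contains no linear space
of codimension at most $2$. So $X\to Z'$ is a finite morphism, and
$$\delta+t\leq l'\leq r=\delta+\epsilon-t.$$

If $t=0$, then \eqref{eq:kernel} gives $l'=\delta$ and $\ker\varphi=0$.
So $X=Z'$ is a linear section of $Z$ of codimension $\epsilon$, and we
are in case (i). Otherwise $t=1$, $l'=r$ and $\dim\ker\varphi=1$. Then
$X$ is a divisor in the cone over $Z$ and misses the vertex. Since $Z$
is projectively normal and $\oo_Z(1)$ generates its Picard group, $X$ is
cut out by a hypersurface. This has degree at least $2$ because $X$ is
non-degenerate, and we are in case (ii).
\end{proof}

\begin{thebibliography}{99}
\bibitem{ccr} L. Chiantini, C. Ciliberto and F. Russo, \emph{On secant
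defective varieties, in particular of dimension 4}, preprint, 2020.
\bibitem{ein} L. Ein, \emph{Varieties with small dual varieties, I},
Invent. Math. \textbf{86} (1986), 63--74.
\bibitem{fu} B. Fu, \emph{Inductive characterizations of hyperquadrics},
Math. Ann. \textbf{340} (2008), 185--194.
\bibitem{fuj} T. Fujita, \emph{Projective threefolds with small secant
varieties}, Sci. Papers College Gen. Ed. Univ. Tokyo \textbf{32} (1982),
33--46.
\bibitem{fh} W. Fulton and J. Hansen, \emph{A connectedness theorem for
projective varieties, with applications to intersections and
singularities of mappings}, Ann. of Math. \textbf{110} (1979), 159--166.
\bibitem{gh} P. Griffiths and J. Harris, \emph{Algebraic geometry and
local differential geometry}, Ann. Sci. \'Ecole Norm. Sup. \textbf{12}
(1979), 355--452.
\bibitem{hw} J.-M. Hwang, \emph{Geometry of minimal rational curves on
Fano manifolds}, ICTP Lect. Notes \textbf{6} (2001), 335--393.
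\bibitem{ir} P. Ionescu and F. Russo, \emph{Conic-connected manifolds},
J. Reine Angew. Math. \textbf{644} (2010), 145--157.
\bibitem{lan} J. M. Landsberg, \emph{On degenerate secant and tangential
varieties and local differential geometry}, Duke Math. J. \textbf{85}
(1996), 605--634.
\bibitem{laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry, I},
Springer, 2004.
\bibitem{lv} R. Lazarsfeld and A. Van de Ven, \emph{Topics in the
geometry of projective space}, DMV Seminar 4, Birkh\"auser, 1984.
\bibitem{mok} N. Mok, \emph{Recognizing certain rational homogeneous
manifolds of Picard number 1 from their varieties of minimal rational
tangents}, AMS/IP Stud. Adv. Math. \textbf{42} (2008), 41--61.
\bibitem{muk} S. Mukai, \emph{Biregular classification of Fano 3-folds
and Fano manifolds of coindex 3}, Proc. Nat. Acad. Sci. U.S.A.
\textbf{86} (1989), 3000--3002.
\bibitem{ohn} M. Ohno, \emph{On odd dimensional projective manifolds
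with smallest secant varieties}, Math. Z. \textbf{226} (1997), 483--498.
\bibitem{rus} F. Russo, \emph{Varieties with quadratic entry locus, I},
Math. Ann. \textbf{344} (2009), 597--617.
\bibitem{rus2} F. Russo, \emph{On the geometry of some special
projective varieties}, Lect. Notes Unione Mat. Ital. 18, Springer, 2016.
\bibitem{sha} D. B. Shapiro, \emph{Compositions of quadratic forms},
de Gruyter, 2000.
\bibitem{sie} J. C. Sierra, \emph{A remark on Zak's theorem on
tangencies}, Math. Res. Lett. \textbf{18} (2011), 783--789.
\bibitem{zak} F. L. Zak, \emph{Tangents and secants of algebraic
varieties}, Transl. Math. Monogr. 127, Amer. Math. Soc., 1993.
\end{thebibliography}

\end{document}
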